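\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Incidences of projective transformations\\ and product set growth in linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We use heights to prove an incidence theorem for complex projective transformations whose power saving does not depend on the number of points. As applications, we establish uniform product set growth for every linear group in characteristic zero, modulo its solvable radical, and we determine the norm of a random walk on such a group up to a bounded power.
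\end{abstract}

\section{Introduction}

This paper concerns the growth of the product sets
$$A^n=\{a_1a_2\cdots a_n : a_i\in A\},$$
where $A$ is a finite set of invertible matrices. The model result, for free groups, is due to Safin \cite{Safin}, who sharpened a theorem of Razborov \cite{Razborov}. We quote it in the form given in \cite{DS}.

\begin{theorem}[Razborov, Safin]
There is $c>0$ such that every finite subset $A$ of a free group which lies in no cyclic subgroup satisfies $|A^n|\geq (c|A|)^{\lfloor (n+1)/2\rfloor}$ for all $n\geq1$.
\end{theorem}

Following Kerr \cite{Kerr}, a group has \emph{uniform product set growth} if, for some $c>0$,
\begin{equation}\label{upsg}
|A^n|\geq (c|A|)^{cn}
\end{equation}
for all finite symmetric generating sets $A$ and all $n$. Bounds of this kind were proved by Button \cite{Button} for triple products in free products and limit groups, by Delzant and Steenbock \cite{DS} for hyperbolic groups, and by Kerr \cite{Kerr} for mapping class groups. These results rest on well-behaved actions on trees or hyperbolic spaces, which a general linear group, such as a dense subgroup of $\SL_2(\C)$, need not have.

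To our knowledge, the problem of proving \eqref{upsg} for linear groups has remained open. Two weaker estimates are known when $A$ is symmetric and generates a Zariski dense subgroup of $\SL_d(\C)$. The uniform exponential growth theorem of Eskin, Mozes and Oh \cite{EMO}, made independent of the group by Breuillard \cite{Gap,Tits}, gives $|A^n|\geq(1+c)^n$, which does not improve as $A$ becomes larger. The product theorem of Helfgott \cite{Helfgott}, Breuillard, Green and Tao \cite{BGT}, and Pyber and Szab\'o \cite{PS} can be iterated to give $|A^n|\geq |A|^{cn^{\gamma}}$ for a small $\gamma>0$, which is not exponential in $n$.

We solve this problem in characteristic zero by treating it as an incidence problem. For finite sets $X,Y\subseteq\Pb^{d-1}(\C)$, where $d\geq2$, and a finite set $T$ of projective transformations, put
$$I(X\times Y,T):=|\{(x,y,f)\in X\times Y\times T: f(x)=y\}|.$$
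When $d=2$ this counts incidences between points and M\"obius transformations. Warren and Wheeler \cite{WW}, extending an idea of Rudnev and Wheeler \cite{RW}, bounded the analogous quantity over $\mathbb F_p$ by fixing a point, which we call the \emph{pivot}. The transformations through the pivot satisfy a linear equation, and become upper triangular after a change of coordinates on each side. A linear incidence theorem can therefore be applied at each pivot, and the results summed. Yao Zhi \cite{Zhi} has recently run this argument with Lewko's sharp point-line bound \cite{Lewko}.

For $X=Y$, these estimates and the complex bound of Solymosi and Tardos \cite{ST} are non-trivial only if $T$ is larger than $X$. The methods of Bourgain \cite{Bourgain} and Murphy \cite{Murphy} reach smaller sets $T$, but still need $|X|$ to be bounded in terms of $|T|$. For \eqref{upsg} we must keep $T$ fixed while $X$ grows without limit. We achieve this by working at all places of a number field at once.

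\subsection{Incidence Results}

Let $M(T)$ be the largest number of elements of $T$ which send one given non-zero proper subspace of $\C^d$ to another. For M\"obius transformations, this is the largest number passing through one point of $\Pb^1\times\Pb^1$. Similarly, for a probability measure $\mu$ on $\GL_d(\C)$, let
$$\kappa(\mu):=\max_{W,W'}\mu\{g: gW=W'\},$$
where $W,W'$ range over non-zero proper subspaces. All measures in this paper are finitely supported. We write $\pi$ for the permutation representation on $\ell^2(\Pb^{d-1}(\C))$, and $\pi(\mu)=\sum_g\mu(g)\pi(g)$. We can now state our main result.\footnote{We write $U\ll V$, $V\gg U$ or $U=O(V)$ when $U\leq CV$ for some $C$ depending only on $d$. Any further dependence is shown by a subscript.}

\begin{theorem}\label{main}
For each $d\geq2$ there is $c=c(d)\in(0,1)$ such that all finite sets $X,Y\subseteq \Pb^{d-1}(\C)$ and $T\subseteq \mathrm{PGL}_d(\C)$ satisfy
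$$I(X\times Y,T)\ll M(T)^{c}\,|T|^{1-c}\,|X|^{1/2}|Y|^{1/2}.$$
More generally, every probability measure $\mu$ on $\GL_d(\C)$ satisfies
$$\|\pi(\mu)\|\ll\kappa(\mu)^c.$$
\end{theorem}

The trivial bound is $|T||X|^{1/2}|Y|^{1/2}$. It is attained when $X\times Y$ is a single point lying on every transformation, so some dependence on $M(T)$ is necessary. The closest earlier results are the uniform spectral gaps of Breuillard \cite{Tits} and of Becker and Breuillard \cite{BB}, which, like ours, depend on the height gap theorem \cite{Gap}. Those results keep such norms uniformly away from $1$. The new feature here is the saving of a fixed power of $\kappa(\mu)$. Our exponent is very small, and we make no claim in positive characteristic.

\subsection{Applications}

Let $\lambda$ be the regular representation of the discrete group $\GL_d(\C)$, and put
$$\beta(\mu):=\max_{F,F'}\mu\{g:gF=F'\},$$
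where $F,F'$ range over complete flags. Thus $\beta(\mu)$ is the largest mass of a coset of a triangularisable subgroup. Such subgroups are amenable, so by Kesten's theorem \cite{Kesten} a heavy coset forces $\|\lambda(\mu)\|$ to be large. Our first application is a converse with polynomial bounds.

\begin{corollary}\label{kesten}
There is $c=c(d)>0$ such that every probability measure $\mu$ on $\GL_d(\C)$ satisfies
$$\beta(\mu)\leq\|\lambda(\mu)\|\ll\beta(\mu)^c.$$
\end{corollary}

Our second application settles the growth problem. The \emph{solvable radical} of a linear group is its largest normal solvable subgroup.

\begin{corollary}\label{growth}
There is $c=c(d)>0$ with the following property. Let $A\subseteq\GL_d(\C)$ be finite and non-empty, and let $\overline A$ be its image in the quotient of $\langle A\rangle$ by its solvable radical. Then
$$|A^n|\geq(c|\overline A|)^{cn}\qquad\text{for all }n\geq1.$$
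In particular, all finitely generated Zariski dense subgroups of $\SL_d(\C)$ have uniform product set growth, with a constant depending only on $d$.
\end{corollary}

The set $A$ need not be symmetric, and $\C$ may be replaced by any field of characteristic zero, whose finitely generated subfields all embed in $\C$. One cannot replace $\overline A$ by $A$ in general: if $A\subseteq F_2\times\mathbb Z$ consists of two free generators and a long central interval, then $|A^n|^{1/n}$ has limit at most $3$. Note also that $|A^3|\leq K|A|$ implies $|A^n|\leq K^{O(n)}|A|$, and hence $|\overline A|\ll K^{O(1)}$. This recovers the fact \cite{BGT,PS} that a set of small tripling is covered by polynomially many cosets of a solvable subgroup.

We finish with two statements about M\"obius transformations. Neither places any restriction on the size of $X$.

\begin{corollary}\label{rich}
Let $X\subseteq\Pb^1(\C)$ be finite and non-empty, let $\alpha>0$, and let $T$ be a finite set of M\"obius transformations with $|f(X)\cap X|\geq\alpha|X|$ for all $f\in T$. Then some point of $\Pb^1\times\Pb^1$ lies on $\gg\alpha^{O(1)}|T|$ of them.
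\end{corollary}

\begin{corollary}\label{expander}
There is an absolute $c>0$ such that all finite sets $A\subseteq\C$ and $X\subseteq\C^*$ satisfy
$$|X+A|\,|X^{-1}+A|\gg|A|^{c}|X|^2.$$
\end{corollary}

\section{Proof of Theorem \ref{main}}

We first describe the strategy. After reducing to matrices in general position over a number field, we measure them against systems of norms, and call a set a \emph{cluster} if its elements all carry one system close to another. Pivoting shows that two clusters with distant targets give almost orthogonal operators. We use this twice. If a cluster contains no large cluster of much smaller radius, then nearly all long words move its target far away, and we gain a power. An extremal counterexample must therefore split into clusters of much smaller radius. Orthogonality and a Poincar\'e inequality then force these to merge into a single small cluster, which is a contradiction.

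For a finite set $S$, write $\pi(S)=\sum_{g\in S}\pi(g)$. Call $S\subseteq\SL_d(\C)$ \emph{generic} if any $d^2$ or fewer of its elements are linearly independent in the matrix algebra $M_d(\C)$, and the same holds for $S^{-1}$. Subsets, inverses and translates of generic sets are generic.

\begin{proposition}\label{generic}
There is $\tau=\tau(d)>0$ such that $\|\pi(S)\|\ll|S|^{1-\tau}$ for every generic set $S$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{generic}]
Since $I(X\times Y,T)=\langle\pi(T)1_X,1_Y\rangle$, it suffices to prove the second statement. By rescaling, we may assume that $\mu$ is supported on $\SL_d(\C)$. Write $\kappa=\kappa(\mu)$. Take independent $g_1,g_2,\dots$ such that $g_1,g_2^{-1},g_3,g_4^{-1},\dots$ have law $\mu$, and let $\nu_j$ be the law of $g_j\cdots g_1$. For $j<d^2$, let $\theta_j$ be the maximum of $\nu_j(V)$ over subspaces $V\subseteq M_d(\C)$ of dimension $j$. Then $\theta_0=0$, and we claim that
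\begin{equation}\label{escape}
\theta_j\leq3\theta_{j-1}^{1/2}+3\kappa^{1/2}.
\end{equation}
We need only consider $V$ containing an invertible matrix. The algebra $\{u:uV\subseteq V\}$ is then proper, so it preserves a non-zero proper subspace $W$, by Burnside's theorem. If $g^{-1}V=g_0^{-1}V$, then $g$ maps $g_0^{-1}W$ to $W$. Hence $g_j^{-1}V$ takes each value with probability at most $\kappa$.

Put $t=3\theta_{j-1}^{1/2}+\kappa^{1/2}$, which we may assume is at most $1$. Distinct $j$-dimensional subspaces meet in $\nu_{j-1}$-measure at most $t^2/9$. So fewer than $2/t$ of them have measure at least $t$, as otherwise the union of $\lceil2/t\rceil$ of them would have measure at least $2-1/2$. Therefore $\nu_j(V)=\E\,\nu_{j-1}(g_j^{-1}V)\leq t+2\kappa/t$, proving \eqref{escape}.

It follows that the symmetric measure $\nu=\nu_{2d^2}$ gives every hyperplane mass $O(\theta)$, where $\theta=\kappa^{2^{-d^2}}$. Now $k$ independent samples from $\nu$ are distinct and generic except with probability $O(k^{d^2}\theta)$. As $\nu$ is the mean of their empirical measure,
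$$\|\pi(\mu)\|^{2d^2}=\|\pi(\nu)\|\ll k^{-\tau}+k^{d^2}\theta.$$
We finish by taking $k=\lceil\theta^{-1/(2d^2)}\rceil$.
\end{proof}

For the proposition, it is enough to bound the compression $\pi_\Omega(S)$ of $\pi(S)$ to $\ell^2(\Omega)$, uniformly over finite sets $\Omega\subseteq\Pb^{d-1}(\C)$. Consider the $\Q$-algebra generated by the entries of $S$, coordinates for the points of $\Omega$, and the inverses of the non-zero coordinates and minors which witness that $S$ is generic and the points are distinct. By the Nullstellensatz it has a homomorphism to $\overline\Q$. This preserves genericity, distinctness and all incidences. We may thus assume that everything is defined over a number field $K$, which we take to have no real places. No constant below depends on $K$.

\paragraph{Norms and heights.}
For each place $v$ of $K$, let $|\cdot|_v$ extend the usual or $p$-adic absolute value of $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. Let $\chi_v$ be $1$ if $v$ is archimedean and $0$ otherwise. Then $\sum n_v\chi_v=1$, and the product formula says that $\sum n_v\log|t|_v=0$ for $t\in K^*$.

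Let $\mathcal X_v$ be the set of norms on $K_v^d$, Hermitian if $\chi_v=1$ and ultrametric otherwise, whose orthogonal bases satisfy $\prod\|e_i\|=|\det(e_1,\dots,e_d)|_v$. Any two norms $p,q\in\mathcal X_v$ have a common orthogonal basis. If $\|e_i\|_q=e^{t_i}\|e_i\|_p$, we set $\rho_v(p,q)=(\sum t_i^2)^{1/2}$. With this metric, $\mathcal X_v$ is the symmetric space or the Bruhat--Tits building of $\SL_d(K_v)$, and is a complete CAT(0) space; see \cite[Chapter II.10]{BH} and \cite{GI,Parreau}. The group acts isometrically by $\|x\|_{gp}=\|g^{-1}x\|_p$. Since $\sum t_i=0$,
\begin{equation}\label{stretch}
\frac{\rho_v(p,q)}{d}\leq\max_{x\neq0}\log\frac{\|x\|_q}{\|x\|_p}\leq\rho_v(p,q).
\end{equation}

An \emph{adelic norm} $o$ is a choice of $o_v\in\mathcal X_v$ for every $v$, equal to the maximum norm for all but finitely many $v$. When a place is fixed, we write $o$ for $o_v$. Define
$$\rho(o,p)=\sum_vn_v\rho_v(o_v,p_v),\qquad h_o(x)=\sum_vn_v\log\|x\|_{o_v}.$$
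The height $h_o$ is well defined on $\Pb^{d-1}(K)$, and satisfies $h_{go}(gx)=h_o(x)$ and $|h_o-h_p|\leq\rho(o,p)$. For $r>0$, we call $A\subseteq\SL_d(K)$ an \emph{$r$-cluster with source $o$ and target $o'$} if $\rho(ao,o')\leq r$ for all $a\in A$. In that case $gA$ is an $r$-cluster with target $go'$, and $A^{-1}$ is an $r$-cluster with target $o$.

We shall use two results on linear groups. The first, due to Mal'cev and Platonov, is that a virtually solvable subgroup of $\GL_d(\C)$ has a triangularisable subgroup of index $O(1)$; see \cite[3.6 and 10.11]{Wehrfritz}. The second is the height gap theorem.

\begin{theorem}[Breuillard \cite{Gap}]\label{gap}
For finite $F\subseteq\GL_d(K)$, let $h(F)=\sum_vn_v\log^+\max_{g\in F}\|g\|_v$, using the standard operator norms. If $\langle F\rangle$ is not virtually solvable, then $\lim_{n\to\infty}h(F^n)/n\gg1$.
\end{theorem}

\paragraph{Pivoting.}
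Fix a point $x$. At each place, the matrices which make $x$ unusually short lie near one hyperplane of the matrix algebra. For $d=2$ this hyperplane consists of the transformations through a pivot $(x,y_v)$, like those considered in \cite{WW}. A hyperplane contains fewer than $d^2$ elements of a generic set, and the product formula makes this linear incidence bound stable under approximation. The use of a spanning set to recover the norm of a product is familiar from the theory of matrix products; see for instance \cite{Feng}.

\begin{lemma}\label{pivot}
Let $m=4d^3$. There is $C_1=C_1(d)$ such that the following holds. Let $A$ be a generic $r$-cluster with source $o$ and target $o'$, and let $z$ be an adelic norm with $\rho(z,o')\geq C_1(r+1)$. Then for each $x\in\Pb^{d-1}(K)$, fewer than $m$ elements $a\in A$ satisfy $h_z(ax)\leq h_o(x)+r$.
\end{lemma}

\begin{proof}
Take distinct $a_1,\dots,a_m\in A$, and regard $x$ as a vector. For each set $J$ of $d^2$ indices, let $D_J\in K^*$ be the determinant of $(a_i)_{i\in J}$, viewed as vectors in $K^{d^2}$. Fix a place $v$, and put
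$$\ell_v=\rho_v(z,o'),\qquad r_v=\sum_{i=1}^m\rho_v(a_io,o').$$
Let $\|b\|$ denote the operator norm of a matrix $b$ from $o_v$ to $o'_v$, so that $\log\|a_i\|\leq\rho_v(a_io,o')$. Expanding in orthogonal bases for $o_v$ and $o'_v$, and using the normalisation of $\mathcal X_v$, we see that any $d^2$ matrices $b_i$ have determinant of absolute value at most $((d^2)!)^{\chi_v}\prod\|b_i\|$. In particular,
$$\delta_{J,v}:=r_v+\chi_v\log\big(d^2\,(d^2)!\big)-\log|D_J|_v\geq0.$$
Put $\delta_v=\sum_J\delta_{J,v}$. The product formula gives $\sum n_v\delta_v\ll r+1$.

By \eqref{stretch} there is $e\neq0$ with $\|e\|_z\geq \exp(\ell_v/d)\|e\|_{o'}$. Take a non-zero linear functional $\eta$ which attains its $o_v$-norm at $x$. The matrix $b:y\mapsto\eta(y)e$ then satisfies $\|bx\|_z\geq\exp(\ell_v/d)\|b\|\|x\|_o$. Writing $b=\sum_{i\in J}c_ia_i$, Cramer's rule gives
$$|c_i|_v\leq((d^2)!)^{\chi_v}\|b\|\exp(r_v)/|D_J|_v.$$
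By the triangle or ultrametric inequality, some $i\in J$ therefore satisfies
$$\log\|a_ix\|_z-\log\|x\|_o\geq\ell_v/d-\delta_v.$$
As $J$ was arbitrary, this fails for fewer than $d^2$ of the $m$ indices. For those indices the left side is still at least $-\ell_v-r_v$. Averaging over $i$, and using $2d^2/m=1/(2d)$, we obtain
$$\frac1m\sum_i\big(\log\|a_ix\|_z-\log\|x\|_o\big)\geq\frac{\ell_v}{2d}-\delta_v-r_v.$$
Summing over the places shows that $h_z(a_ix)-h_o(x)\geq\rho(z,o')/(2d)-O(r+1)$ for some $i$. This exceeds $r$ if $C_1$ is large enough.
\end{proof}

Next we sum over the pivots.

\begin{lemma}\label{clusters}
There are $m_0\in\mathbb N$, $\varepsilon_0>0$ and $C_2\geq1$, depending only on $d$, with the following properties. Let $A,B$ be non-empty generic $r$-clusters, with sources $o,p$ and targets $o',p'$ respectively.
\begin{itemize}
\item[(a)] If $|A|\geq m_0$, then $r\geq\varepsilon_0$.
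\item[(b)] If $A=B$ and $|A|\geq m_0$, then $\rho(o,p)+\rho(o',p')\ll r$.
\item[(c)] If $\rho(o',p')\geq C_2r$, then $\|\pi(B)^*\pi(A)\|\ll|A||B|\big(|A|^{-1/2}+|B|^{-1/2}\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $m_0\geq2m$ large. For (a), take distinct $a_1,\dots,a_{m_0}\in A$ and let $F=\{a_1^{-1}a_i:i\leq m_0\}$. If $\langle F\rangle$ were virtually solvable, then $d^2$ of the $a_i$ would lie in one coset of a triangularisable group, and would be linearly dependent. Hence Theorem \ref{gap} applies. Replacing the standard norms by $o$ changes $h(F^n)$ by an amount bounded independently of $n$, so
$$1\ll\lim_{n\to\infty} h(F^n)/n\leq\sum_{g\in F}\rho(go,o)\leq2m_0r.$$

Now choose $C_2$ so that $C_2r\geq C_1(r+1)$ whenever $r\geq\varepsilon_0$. Part (c) is trivial if $|A|<m_0$, so suppose that $|A|\geq m_0$ and $\rho(o',p')\geq C_2r$. Call $a\in A$ \emph{exceptional for $x$} if $h_{p'}(ax)\leq h_o(x)+r$, and $b\in B$ \emph{exceptional for $y$} if $h_{o'}(by)\leq h_p(y)+r$. By Lemma \ref{pivot}, each point has fewer than $m$ exceptional elements of either kind.

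Suppose that $ax=by$. If $a$ is not exceptional for $x$, then
$$h_p(y)\geq h_{p'}(by)-r=h_{p'}(ax)-r>h_o(x).$$
Likewise, if $b$ is not exceptional for $y$, then $h_o(x)>h_p(y)$. So at least one of $a,b$ is exceptional.

If $A=B$, taking $x=y$ and $a=b$ gives $|A|<2m$, which is false. In the setting of (b) we therefore have $\rho(o',p')<C_2r$, and also $\rho(o,p)=\rho(ao,ap)\leq(C_2+2)r$.

For (c), let $f,f'$ be non-negative unit vectors. We must bound the sum of $f(x)f'(y)$ over the solutions of $ax=by$. Among solutions with $a$ exceptional, each $x$ occurs at most $m|B|$ times and each $y$ at most $|A||B|$ times. By Cauchy--Schwarz they contribute at most $m^{1/2}|A|^{1/2}|B|$. The solutions with $b$ exceptional are handled symmetrically.
\end{proof}

In part (c), and for the rest of this section, $\pi$ acts on $\ell^2(\Pb^{d-1}(K))$. This is all we need, since $\Omega\subseteq\Pb^{d-1}(K)$.

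\paragraph{A single scale.}
The next lemma says that if a long random product stays small, then one of its factors is much smaller in suitable norms. It is a first moment variant of the martingale argument which Mendel and Naor \cite{MN} use to establish Ball's metric Markov cotype.

\begin{lemma}\label{martingale}
Let $g_1,\dots,g_N$ be independent, finitely supported random elements of $\SL_d(K)$, and let $o$ be an adelic norm. Then there are an index $j$ and adelic norms $p,p'$ such that
$$\E\rho(g_jp,p')\ll N^{-1/2}\,\E\rho(g_1\cdots g_No,o).$$
\end{lemma}

\begin{proof}
Work first at one place $v$, and put $D=\E\rho_v(g_1\cdots g_No,o)$. Set $p_N=o_v$, and let $p_{j-1}$ be the barycentre of $g_jp_j$, that is, the minimiser of $\E\rho_v(\cdot,g_jp_j)^2$; see \cite{Sturm}. Write
$$Y_j=g_1\cdots g_jp_j,\qquad s_j=\rho_v(Y_j,o),\qquad \Delta_j=\rho_v(Y_{j-1},Y_j)=\rho_v(p_{j-1},g_jp_j).$$
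Let $\alpha_j$ be the Alexandrov angle at $Y_{j-1}$ between $o$ and $Y_j$, taken to be a right angle if $s_{j-1}\Delta_j=0$. Given $g_1,\dots,g_{j-1}$, the point $Y_{j-1}$ is the barycentre of $Y_j$. The CAT(0) law of cosines and the first variation formula \cite[II.1.9 and II.3.6]{BH} therefore give
$$s_j^2\geq s_{j-1}^2+\Delta_j^2-2s_{j-1}\Delta_j\cos\alpha_j,\qquad \E(\Delta_j\cos\alpha_j\mid g_1,\dots,g_{j-1})\leq0.$$
In particular $s_j\geq s_{j-1}-\Delta_j\cos\alpha_j$, so $\E s_j$ is non-decreasing. Thus $\E s_j\leq D$ and $\E\Delta_j\leq2D$.

Suppose $D>0$, and put $F_j=(D^2+s_j^2)^{1/2}$ and $u_j=s_{j-1}\Delta_j\cos\alpha_j/F_{j-1}$. Then $\E u_j\leq0$, and
$$F_j^2-(F_{j-1}-u_j)^2\geq\Delta_j^2-u_j^2\geq\Delta_j^2D^2/F_{j-1}^2.$$
Since $|F_{j-1}-u_j|\leq F_j\leq F_{j-1}+\Delta_j$, this implies
$$F_j-F_{j-1}+u_j\geq\frac{\Delta_j^2D^2}{2F_{j-1}^2(F_{j-1}+\Delta_j)}.$$
The event $s_{j-1}\leq2D$ has probability at least $1/2$, is independent of $\Delta_j$, and implies $F_{j-1}\leq3D$. Taking expectations and applying Cauchy--Schwarz,
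$$\E F_j-\E F_{j-1}\geq\frac1{36}\,\E\frac{\Delta_j^2}{3D+\Delta_j}\geq\frac{(\E\Delta_j)^2}{180D}.$$
As $\E F_N-F_0\leq D$, we conclude that $\sum_j\E\Delta_j\leq(180N)^{1/2}D$. This also holds if $D=0$.

For all but finitely many $v$, every $p_j$ equals $o_v$, so the $p_j$ define adelic norms. We sum over the places and choose the best $j$.
\end{proof}

\begin{lemma}\label{single}
For each $\varepsilon>0$ there is $\gamma=\gamma(d,\varepsilon)>0$ such that the following holds. Let $A$ be a generic $R$-cluster with at most $k$ elements, containing no $\varepsilon R$-cluster with $k^{1/2}$ or more elements. Then $\|\pi(A)\|\ll_\varepsilon k^{1-\gamma}$.
\end{lemma}

\begin{proof}
Let $o'$ be the target of $A$, and let $N$ be an even integer, large in terms of $d$ and $\varepsilon$. Call $(a_1,\dots,a_N)$, with all $a_j\in A$, \emph{short} if $g=a_1a_2^{-1}\cdots a_{N-1}a_N^{-1}$ satisfies $\rho(go',o')<C_2R$. Let $\delta k^N$ be the number of short tuples. For any other tuple, Lemma \ref{clusters}(c) applies to $gA$ and $A$. Hence
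\begin{equation}\label{expand}
\|\pi(A)\|^{N+2}=\big\|\pi(A)^*\big(\pi(A)\pi(A)^*\big)^{N/2}\pi(A)\big\|\ll(\delta+k^{-1/2})k^{N+2}.
\end{equation}

To bound $\delta$, put $n=m_0+1$, and consider the $N\times n$ arrays of elements of $A$ in which every choice of one entry from each row is short. Applying H\"older's inequality once in each coordinate, as in Erd\H{o}s's box theorem \cite{Erdos}, shows that there are at least $\delta^{n^N}k^{nN}$ such arrays. Given one of them, choose $a_j$ uniformly from its $j$th row, and apply Lemma \ref{martingale} to the factors $a_j^{\pm1}$ and the norm $o'$. We find that some row is an $r$-cluster, where $r=O(RN^{-1/2})$ does not depend on the array.

We now count the $n$-tuples which are $r$-clusters. Only $O(k^{n-1})$ have a repeated entry. For the others, Lemma \ref{clusters}(b) shows that the first $m_0$ entries determine the source and target up to distance $O(r)$. The possible last entries thus form a single $O(r)$-cluster. For large $N$ this is an $\varepsilon R$-cluster, and so has fewer than $k^{1/2}$ elements. There are therefore $O(Nk^{nN-1/2})$ arrays, whence $\delta\ll_\varepsilon k^{-1/(2n^N)}$. The lemma follows from \eqref{expand}.
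\end{proof}

\paragraph{Merging clusters.}
Our last ingredient is a Poincar\'e inequality. Inequalities of this type for buildings and symmetric spaces appear in the work of Naor and Silberman \cite{NS}. We give a direct proof, since we need uniformity over all places.

\begin{lemma}\label{poincare}
Let $S$ be finite, and let $w$ be a symmetric probability measure on $S\times S$, whose marginal we also denote by $w$. Suppose that $w(Z)w(Z^c)\leq4w(Z\times Z^c)$ for all $Z\subseteq S$. Then for any adelic norms $p(a)$, $a\in S$, there is an adelic norm $q$ with
$$\sum_aw(a)\rho(p(a),q)\ll1+\sum_{a,b}w(a,b)\rho(p(a),p(b)).$$
\end{lemma}

\begin{proof}
Write $\E_w$ for the average over $(a,b)$ with law $w$, and $\E$ for the average over independent $a,b$ with the marginal law. Fix $v$, abbreviate $\|\cdot\|_{p(a)}$ to $\|\cdot\|_a$, and put $L=\chi_v+\E_w\rho_v(p(a),p(b))$. It suffices to find $q\in\mathcal X_v$ with $\E\rho_v(p(a),q)\ll L$. At places where all the $p(a)$ agree, we take their common value.

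The hypothesis says that $\E\psi\leq4\E_w\psi$ for $\psi(a,b)=|1_Z(a)-1_Z(b)|$. The same then holds for non-negative combinations of such functions. These include $|\varphi(a)-\varphi(b)|$ for real $\varphi$, and the indicator that $a,b$ lie in different parts of a partition. We deduce that for $\varphi:S\to\mathbb R$, $\zeta:S\to K_v$ and $r_0>0$,
\begin{align}
\E|\varphi(a)-\E\varphi|&\ll\E_w|\varphi(a)-\varphi(b)|,\label{real}\\
\E\log^+\frac{|\zeta(a)-\zeta(b)|_v}{r_0}&\ll\chi_v+\E_w\log^+\frac{|\zeta(a)-\zeta(b)|_v}{r_0}.\label{log}
\end{align}
For \eqref{log}, partition $K_v$ into closed balls of radius $s$, and integrate against $ds/s$ over $s\geq r_0$. When $K_v=\C$, use instead a randomly translated square grid of side $s$, which separates points at distance $t$ with probability comparable to $\min(1,t/s)$.

We claim that for any independent vectors $e,e'$ there is $t\in K_v$ with
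\begin{equation}\label{lift}
\E\log\frac{\|e'+te\|_a}{\min_s\|e'+se\|_a}\ll L.
\end{equation}
Let the minimum be attained at $s=\zeta(a)$, and write it as $r(a)\|e\|_a$. The logarithm in \eqref{lift} equals
$$\log^+\big(|t-\zeta(a)|_v/r(a)\big)+O(\chi_v).$$
By \eqref{stretch}, its value at $t=\zeta(b)$ is at most $2\rho_v(p(a),p(b))$, and so is $|\log r(a)-\log r(b)|$. Define $r_0$ by $\log r_0=\E\log r(a)$. By \eqref{real}, interchanging $r(a)$ and $r_0$ costs $O(L)$ under either average. Hence \eqref{log} proves \eqref{lift} for some $t=\zeta(b)$. The same argument applies in any quotient of $K_v^d$, since the upper bound in \eqref{stretch} passes to quotient norms.

The \emph{defect} of a basis $e_1,\dots,e_j$ of a normed space is $\sum\log\|e_i\|-\log\|e_1\wedge\dots\wedge e_j\|\geq0$. Induction on the dimension gives a basis of $K_v^d$ whose mean defect $D$, with respect to the norms $p(a)$, is $O(L)$. Indeed, choose any $e_1\neq0$, take such a basis for the quotient norms modulo $e_1$, and lift each of its vectors using \eqref{lift}. The defect increases by precisely the sum of the logarithms in \eqref{lift}.

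Let $q$ make this basis orthogonal, with $\log\|e_i\|_q=\E\log\|e_i\|_a-D/d$. Then $q\in\mathcal X_v$, and the triangle or ultrametric inequality gives
$$\max_{x\neq0}\log\frac{\|x\|_a}{\|x\|_q}\leq\sum_i\big|\log\|e_i\|_a-\E\log\|e_i\|_a\big|+\frac Dd+O(\chi_v).$$
The right side has mean $O(L)$ by \eqref{real}, and \eqref{stretch} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
Let $\varepsilon$ be small in terms of $d$, take $\gamma$ from Lemma \ref{single}, and put $\tau=\min(\gamma/2,\varepsilon^2,1/10)$. Implied constants in this proof do not depend on $\varepsilon$.

Fix $\Omega$, and replace $S$ by a non-empty subset which maximises $\|\pi_\Omega(S)\|/|S|^{1-\tau}$. Write $k=|S|$ and $\sigma=\|\pi_\Omega(S)\|\leq k$. The maximum is bounded unless $\sigma\geq k^{1-\tau}$ and $k$ is large in terms of $d$ and $\varepsilon$. We assume both, and seek a contradiction.

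For $Z\subseteq S$, put $\theta_Z=|Z|/k$ and $T_Z=\pi_\Omega(Z)/\sigma$. By maximality,
$$\|T_Z\|\leq\theta_Z^{1-\tau}\leq\theta_Z+\tau.$$
These matrices have non-negative entries. Hence the norm of a product of them and their adjoints can only increase if we remove the compressions. Also, by Perron--Frobenius, there are non-negative unit vectors $f_0,f_1$ with $T_Sf_0=f_1$ and $T_S^*f_1=f_0$. Define a symmetric probability measure on $S\times S$ by $w(a,b)=\langle T_{\{a\}}f_0,T_{\{b\}}f_0\rangle$. Its marginal $w(Z)=\langle T_Zf_0,f_1\rangle$ satisfies
\begin{equation}\label{marginal}
\|T_Z\|\geq w(Z)\geq1-(1-\theta_Z)^{1-\tau}\geq(1-\tau)\theta_Z.
\end{equation}
If $w(Z)\leq1/2$, then
$$w(Z\times Z)\leq\theta_Z^{2-2\tau}\leq(1-\tau)^{-2}2^{2\tau-1}w(Z)\leq\tfrac34w(Z).$$
So $w$ satisfies the hypothesis of Lemma \ref{poincare}. Expanding squares and using \eqref{marginal}, we also obtain
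\begin{equation}\label{stable}
\|T_Zf_0-\theta_Zf_1\|^2\leq5\tau,\qquad\|T_Z^*f_1-\theta_Zf_0\|^2\leq5\tau.
\end{equation}

Let $R_0$ be the infimum of those $r$ for which $S$ contains an $r$-cluster with at least $k/2$ elements. By Lemma \ref{clusters}(a), $R_0>0$. Choose a $2R_0$-cluster $A\subseteq S$ with $|A|\geq k/2$, source $o$ and target $o'$. Put
$$R=2C_2R_0,\qquad Z=\{z\in S:\rho(zo,o')>R\}.$$
For $z\in Z$, the clusters $z^{-1}A$ and $A^{-1}$ have targets more than $R$ apart, so Lemma \ref{clusters}(c) gives $\|\pi(A)\pi(z)^*\pi(A)\|\ll k^{3/2}$. Summing over $z$, and applying \eqref{stable} three times,
$$\theta_A^2\theta_Z-3\sqrt{5\tau}\leq\|T_AT_Z^*T_A\|\ll k^{3\tau-1/2}.$$
Thus $\theta_Z\ll\varepsilon$.

Remove from $S\setminus Z$ disjoint $\varepsilon R$-clusters $A_1,A_2,\dots$, each with at least $k^{1/2}$ elements, for as long as possible. By Lemma \ref{single} and $\tau\leq\gamma/2$, the remainder $E$ has $\|T_E\|\leq\varepsilon$. By \eqref{marginal}, the set $E\cup Z$ has both density and $w$-measure $O(\varepsilon)$. In particular at least one cluster was removed, so $\varepsilon R\geq\varepsilon_0$.

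For $a\in A_i$, let $p(a)$ and $p'(a)$ be the source and target of $A_i$. For $a\in E\cup Z$, let them be $o$ and $o'$. Each $A_i$ is also an $R$-cluster with source $o$ and target $o'$, so Lemma \ref{clusters}(b) gives
$$\rho(p(a),o)+\rho(p'(a),o')\ll R\qquad\text{for all }a\in S.$$
If the targets of $A_i$ and $A_j$ are at least $C_2\varepsilon R$ apart, then Lemma \ref{clusters}(c) gives $w(A_i\times A_j)\ll\theta_{A_i}\theta_{A_j}k^{2\tau-1/4}$. Such pairs therefore have total measure at most $\varepsilon$. Altogether,
$$\sum_{a,b}w(a,b)\rho(p'(a),p'(b))\ll\varepsilon R.$$
We apply Lemma \ref{poincare}, recalling that $1\ll\varepsilon R$ and $w(a)\geq(1-\tau)/k$. This yields $q'$ with
$$\frac1k\sum_{a\in S}\rho(p'(a),q')\ll\varepsilon R.$$
Now repeat this step with the clusters $A_i^{-1}$ and the measure $\langle T_{\{a\}}^*f_1,T_{\{b\}}^*f_1\rangle$, which has the same marginal and obeys the same estimates. This yields $q$ such that $\rho(p(a),q)$ also has average $O(\varepsilon R)$.

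For $a\notin E\cup Z$ we have
$$\rho(aq,q')\leq\rho(q,p(a))+\varepsilon R+\rho(p'(a),q').$$
By Markov's inequality, at least half of $S$ forms an $O(\varepsilon R_0)$-cluster. For small $\varepsilon$ this contradicts the definition of $R_0$.
\end{proof}

\section{Applications}

We now deduce the four corollaries. The first uses a fact which also appears in \cite{WW}: transformations which share a pivot can be made triangular together.

\begin{proof}[Proof of Corollary \ref{kesten}]
Restricting $\mu$ to a coset of a triangularisable group cannot increase $\|\lambda(\mu)\|$. By Kesten's theorem, the restriction has norm equal to its mass. This proves the lower bound.

For the upper bound, write $\beta=\beta(\mu)$, and suppose that every element of the support maps $F$ to $F'$, where these are flags of $j$ non-zero proper subspaces. We show by downward induction on $j$ that $\|\lambda(\mu)\|\ll\beta^{c_j}$ for some $c_j>0$. The case $j=0$ is the corollary, and for $j=d-1$ we have $\beta=1$.

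Let $j<d-1$. Multiplying on both sides by fixed matrices, we may assume that $\mu$ is supported on the block upper triangular group $P$ which stabilises $F=F'$. Some diagonal block has size $e\geq2$, and through it $P$ acts on $\Pb^{e-1}(\C)$. Let $\pi$ be the resulting representation. Every non-negative measure $\nu$ on $P$ satisfies the standard inequality $\|\lambda(\nu)\|\leq\|\pi(\nu)\|$. Indeed, $\lambda$ restricts to a multiple of the regular representation of $P$. Fix a point $x_0$, and for $f\in\ell^2(P)$ put $\tilde f(x)=(\sum_{hx_0=x}|f(h)|^2)^{1/2}$. Then $\|\tilde f\|=\|f\|$, and $|\langle\lambda(g)f,f'\rangle|\leq\langle\pi(g)\tilde f,\tilde f'\rangle$ by Cauchy--Schwarz.

Repeatedly remove from $\mu$ a piece of mass at least $\beta^{1/2}$ whose elements send one flag of $j+1$ subspaces to another, until none is left. After normalisation, each piece has its value of $\beta$ at most $\beta^{1/2}$. By induction the pieces together contribute $O(\beta^{c_{j+1}/2})$ to the norm. If the remainder has mass $s>0$, then its normalised image in $\GL_e(\C)$ has $\kappa\leq\beta^{1/2}/s$. By Theorem \ref{main}, it contributes $O(s^{1-c}\beta^{c/2})$, which completes the induction.
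\end{proof}

For the growth theorem, we construct a measure with small $\beta$ on a bounded power of $A$.

\begin{proof}[Proof of Corollary \ref{growth}]
Let $\Gamma=\langle A\rangle$ and $k=|\overline A|$. By taking $c$ small we may assume that $k$ is large. Choose a set $A_0\subseteq A$ of $k$ elements which are distinct modulo the radical. Among the unital subalgebras $\mathcal A\subseteq M_d(\C)$ such that
$$|A_0\cap a_0\mathcal A|\geq k^{\dim\mathcal A/d^2}\quad\text{for some }a_0\in A_0,$$
choose one of least dimension; the full matrix algebra is a candidate. Put $H=a_0^{-1}A_0\cap\mathcal A$.

Suppose that a complete flag $F$ is not fixed by all of $H$. The elements of $\mathcal A$ which preserve $F$ form a smaller algebra $\mathcal A_F$. If $h,h_0\in H$ and $hF=h_0F$, then $a_0h\in a_0h_0\mathcal A_F$. By minimality, for every $F'$,
\begin{equation}\label{spread}
|\{h\in H:hF=F'\}|\leq k^{-1/d^2}|H|.
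\end{equation}

Let $U$ be the linear span of the $\Gamma$-conjugates of $H$. Since $|H|>1$, the set $H$ is not contained in the radical, so its normal closure is not solvable. Hence no complete flag is preserved by all of $U$. Moreover, $U$ is already spanned by the sets $\gamma^{-1}H\gamma$, where $\gamma$ is a product of at most $d^2$ elements of $A$. Indeed, the spans obtained from products of length at most $0,1,2,\dots$ grow strictly until they are invariant under conjugation by $A$, and hence by $\Gamma$.

We can therefore choose such products $\gamma_1,\dots,\gamma_s$, with $s\leq d^2$, so that the sets $u_i^{-1}Hu_i$ span $U$, where $u_1=\gamma_1$ and $u_{i+1}=\gamma_{i+1}a_0u_i$. This is because $U$ is invariant under conjugation by $a_0u_i$, so some choice of $\gamma_{i+1}$ enlarges the span whenever it is not yet $U$.

Take $h_1,\dots,h_s$ independently and uniformly from $H$, and let $\mu$ be the law of
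$$g=(a_0h_s)\gamma_s\cdots(a_0h_1)\gamma_1=a_0u_s\,(u_s^{-1}h_su_s)\cdots(u_1^{-1}h_1u_1).$$
It is supported on $A^L$ for some $1\leq L\leq d^2(d^2+1)$. Given a complete flag $F$, let $i$ be the first index such that $u_i^{-1}Hu_i$ does not fix $F$. Conditioning on all the variables except $h_i$ and applying \eqref{spread} to $u_iF$, we see that $gF$ takes each value with probability at most $k^{-1/d^2}$. As $k$ is large, Corollary \ref{kesten} gives $\|\lambda(\mu)\|\leq k^{-c'}$ for some $c'=c'(d)>0$. By Cauchy--Schwarz,
$$|A^{Lt}|\geq\|\mu^{*t}\|_2^{-2}\geq\|\lambda(\mu)\|^{-2t}\geq k^{2c't}\qquad\text{for all }t\geq1.$$
Since $|A^n|$ is non-decreasing, $|A^n|\geq k^{c'n/L}$ for $n\geq L$. For $n<L$ we have $|A^n|\geq k\geq k^{n/L}$.

Finally, the solvable radical of a Zariski dense subgroup of $\SL_d(\C)$ is central, so in that case $|\overline A|\geq|A|/d$.
\end{proof}

The last two corollaries follow directly from the case $d=2$ of the incidence bound.

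\begin{proof}[Proof of Corollary \ref{rich}]
Theorem \ref{main} gives
$$\alpha|T||X|\leq I(X\times X,T)\ll M(T)^c|T|^{1-c}|X|,$$
and so $M(T)\gg\alpha^{1/c}|T|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{expander}]
Let $T$ consist of the $|A|^2$ transformations $y\mapsto a+1/(y-b)$ with $a,b\in A$. At most $|A|$ of them pass through any point of $\Pb^1\times\Pb^1$. Each contains the points $(x+b,x^{-1}+a)$ for all $x\in X$. Therefore
$$|A|^2|X|\leq I\big((X+A)\times(X^{-1}+A),T\big)\ll|A|^{2-c}|X+A|^{1/2}|X^{-1}+A|^{1/2},$$
which rearranges to the claimed bound.
\end{proof}

\end{document}
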